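\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\asat}{\alpha_{\mathrm{sat}}}
\newcommand{\acond}{\alpha_{\mathrm{cond}}}
\newcommand{\Act}{\mathsf{Act}}
\newcommand{\Bad}{\mathsf{Bad}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\loc}[1]{[\![#1]\!]}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\dist}{dist}

\title{Counting solutions to random CNF formulas beyond condensation}
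\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a polynomial-time algorithm that estimates the number $Z$ of solutions of a random $k$-SAT formula in the condensed phase. For all large $k$ and all densities at least $2^{-k/200}$ below the satisfiability threshold, it approximates $\ln Z$ with high probability to within $n^{O(\log k/k)}$. The algorithm uses $O(\log n)$ bits of advice that do not depend on the formula. Previous counting algorithms stop at the condensation threshold, which was reached by He, Li and Yang. Above that threshold a few clusters of solutions can dominate $Z$, and distant variables become correlated. We replace $Z$ by a capped sum over clusters, prove that a local recursion predicts how this sum responds to a new clause, and show that the sum determines $Z$.
\end{abstract}

\maketitle

\section{Introduction}

Consider a random $k$-CNF formula $\Phi$ with $n$ variables and $m=\lfloor\alpha n\rfloor$ clauses. For large $k$, Ding, Sly and Sun \cite{DSS} proved that its solutions disappear at a sharp density $\asat=2^k\ln2-\frac12(1+\ln2)+o_k(1)$. Efficient algorithms are known to find a solution only up to density $(1+o_k(1))2^k\ln k/k$ \cite{Coj10}, and there is evidence of a computational barrier at this scale \cite{AC08,BH21}.

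Algorithms for estimating the number $Z(\Phi)$ of solutions have advanced further. Montanari and Shah \cite{MS07} treated a soft version of the problem at densities of order $\ln k/k$. Galanis, Goldberg, Guo and Yang \cite{GGGY} adapted a method of Moitra \cite{Moi19} to obtain a fully polynomial-time approximation scheme (FPTAS) for $\alpha<2^{k/301}$, and they raised the problem of getting closer to $\asat$. Later work \cite{CGG,HWY,CLW} reached $2^k/\mathrm{poly}(k)$, and sampling is now possible up to the reconstruction threshold \cite{GSZ,WYYZ}. He, Li and Yang \cite[Theorems 1.1 and 1.2]{HLY} gave, for large $k$, an FPTAS at every density below the \emph{condensation threshold}
\[
\acond=2^k\ln2-\tfrac32\ln2+o_k(1).
\]

Above $\acond$, two random solutions lie in the same small cluster with non-vanishing probability. The decay of correlations behind all of these algorithms is then lost. The recursion of \cite{HLY} fails or errs by a factor exponential in $n$ \cite[Corollary 8.4]{HLY}, and counting in this phase is left open there.

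In this paper we show that $\ln Z(\Phi)$ can still be computed, up to an arbitrarily small power of $n$ when $k$ is large, on all but an exponentially small part of the condensed phase.

\subsection{The model and the main result}

Let $\Phi(k,n,m)$ consist of $m$ independent clauses, each uniform among the $2^k\binom nk$ clauses on $k$ distinct variables. An event holds \emph{w.h.p.} if its probability tends to $1$ as $n\to\infty$, with $k$ and $\alpha$ fixed.

\begin{theorem}\label{thm:main}
There are absolute constants $C,k_0$ such that the following holds for all $k\ge k_0$ and all $\alpha\le\asat-2^{-k/200}$. There is a randomised polynomial-time algorithm which, given $\Phi=\Phi(k,n,\lfloor\alpha n\rfloor)$ and $O(\log n)$ bits of advice depending only on $k$, $\alpha$ and $n$, outputs a number $\widehat Z$ that satisfies, w.h.p.,
\[
\bigl|\ln\widehat Z-\ln Z(\Phi)\bigr|\le n^{C\ln k/k}.
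\]
\end{theorem}

The error should be compared with $\sqrt n$. That is the scale on which the local statistics of the formula fluctuate, and the scale at which concentration arguments stop. Theorem~\ref{thm:main} says that, up to a much smaller remainder, the fluctuations of $\ln Z(\Phi)$ are efficiently computable from $\Phi$. This holds although no efficient way to find any of the clusters is known.

The theorem has three limitations. First, it does not give an FPTAS. We do not expect one to exist, since accurate counting in this phase is tied to recovering the heavy clusters; see \cite[Appendix D]{HLY}. Second, we do not know how to compute the advice efficiently. It consists of three numbers, the main one being an additive centring constant. Third, densities within $2^{-k/200}$ of $\asat$ are not covered, whereas the whole condensed phase has width $\ln2-\frac12+o_k(1)$.

For $\alpha<2^k\ln2-2$ the theorem follows from the FPTAS of \cite{HLY}, so from now on we assume that
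\[
2^k\ln2-2\le\alpha\le\asat-2^{-k/200}.
\]
In this range, the only result about random formulas that we quote is that they are w.h.p.\ satisfiable below $\asat$ \cite{DSS}.

\subsection{Related work}

The closest result on the condensed phase concerns random \emph{regular} NAE-SAT. There, Sly, Sun and Zhang \cite{SSZ} determined $\frac1n\ln Z$ in the limit, and Nam, Sly and Sohn \cite{NSS} showed that $\ln Z$ is tight around an explicit sequence. That model has no fluctuations of degrees or of local fields, so the estimate need not depend on the formula.

Several of our tools come from earlier work. The description of a cluster by its frozen variables and free components follows \cite{SSZ,NSS}, and the separation and freezing of clusters go back to \cite{MMZ05,AR09}. Our recursion is a form of the one-step replica symmetry breaking cavity equations of statistical physics \cite{MPZ02,KMRSZ,MRS08}, evaluated along self-avoiding paths as in \cite{Wei06}. We analyse it by deleting variables, tracking joint moments and using cancellation over random signs. This strategy was used for the uniform distribution on solutions in \cite{HLY}; see also \cite{Tal01}.

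\subsection{Algorithm overview}

Let $S_\gamma$ be the logarithm of the size of a cluster $\gamma$, so that $Z=\sum_\gamma e^{S_\gamma}$. We work with the sum
\[
N_y(s)=\sum_\gamma\min\{1,e^{y(S_\gamma-s)}\}.
\]
The exponent $y\le1$ shifts weight towards smaller clusters. The cap at level $s$ ensures that no single cluster matters when $N_y(s)$ is large. Moreover, if $N_y(s)$ is large then it stays large when a variable is deleted, which allows an induction over subformulas.

Without the cap, a new variable would multiply the weight of each cluster by a local factor. This leads to a recursion whose messages are distributions on the possible states of a variable within a cluster. We show that the messages describe the weighted clusters correctly, with an error that is a small multiple of the weight $\eta$ of the clusters affected by the cap.

The main difficulty is to choose $y$ and $s$ so that $\eta$ is small and yet clusters of size about $e^s$ exist. Both facts come from one identity: $S_\gamma$ is a sum of local entropies, whose average the messages predict to be a number $\bar e(y)$. Capped clusters gain less from a free variable than the messages assume, and so they create a deficit in local entropy. For $s$ near $n\bar e(y)$ there is no room for such a deficit, which forces $\eta$ down to about $n^{-1/2}$. Conversely, for $s$ slightly below $n\bar e(y)$, the identity cannot hold if almost no cluster reaches level $s$.

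The messages therefore predict the effect of one clause on $\ln N_y(s)$ to within about $n^{-1/2}$. Adding up $m$ such predictions could lose $\sqrt n$. We insert them in a martingale representation instead, so that their errors are orthogonal.

To remove the advice by this method, one would need the \emph{mean} error of a prediction to be about $1/n$. It would also be interesting to reduce the final error to any function tending to infinity, as \cite{NSS} suggests is possible.

\section{Notation}\label{sec:notation}

We write $C,c$ for positive absolute constants and $C_k$ for constants depending on $k$. We write $a\lesssim b$ if $a\le C_kn^{C\ln k/k}b$. The symbol $\delta$ denotes any non-negative quantity that is $\lesssim n^{-1/2}$, and a quantity is \emph{negligible} if it is $n^{-\omega(1)}$. We write $\avg_u$ for an average over variables and $\mu(F)$ for an integral. Our parameters are
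\begin{gather*}
\theta=2^{-k/3},\qquad \lambda=2^{-k/20},\qquad y_0=2^{-k/100},\qquad \kappa=k^32^{-k/2},\qquad \beta=4/k,\qquad q_0=1000,\\
L=\lceil n^{100/k}\rceil,\qquad B=L\ln^5n,\qquad R=\lceil5\log_2n/k\rceil.
\end{gather*}
The appendix lists the other recurring symbols.

Until the last step of the proof, $\Phi$ is a \emph{Poisson formula}: each possible clause occurs an independent Poisson number of times, with mean $m/(2^k\binom nk)$. It may have any number $n'=n+O(\ln^3n)$ of variables, and all bounds are uniform in $n'$. Deleting a variable $v$ and its clauses leaves a Poisson formula $\Phi-v$, which is independent of the deleted clauses. An $L^q$ norm $\norm{\cdot}_q$ also averages over any unspecified variables or clauses, chosen uniformly. For a signed measure, $\norm{\cdot}$ is the $\ell^1$ norm.

Let $F$ be a square-integrable function of a Poisson process of total intensity $M\ge1$, and let $\nabla_cF$ be its change when the point $c$ is added. Give the points independent uniform arrival times $t_c\in[0,1]$. The Clark--Ocone formula \cite{LP11} states that
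\begin{equation}\label{eq:CO}
F-\Ex F=\sum_cH(c,t_c)-M\int_0^1\Ex_cH(c,t)\,dt,\qquad H(c,t)=\Ex[\nabla_cF\mid\text{points before }t].
\end{equation}
For any predictable $H$, the right-hand side has second moment $M\,\Ex H(c,t)^2$, with $c$ and $t$ random. Kunita's inequality \cite[Theorem 4.4.23]{App09} applied to \eqref{eq:CO} gives
\begin{equation}\label{eq:poincare}
\norm{F-\Ex F}_q\le C(q)\sqrt M\,\norm{\nabla_cF}_q\qquad(q\ge2).
\end{equation}

Two variables are adjacent if they share a clause. By comparison with a Galton--Watson process, the number of variables within distance $j$ of a given one has $L^q$ norm at most $C(k,q)(k^22^k)^j$. The probability that a given variable lies in more than $\ln n$ clauses is negligible.

\section{Clusters and frozen variables}\label{sec:clusters}

Assignments take values in $\{-1,+1\}$.

\begin{definition}
A formula on $n'$ variables is \emph{clustered} if its solutions can be partitioned into \emph{clusters} with the following properties.
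\begin{enumerate}[(i)]
\item Solutions in the same cluster differ on at most $\theta n'/2$ variables.
\item Solutions $\sigma,\tau$ in different clusters satisfy $|\avg_u\sigma_u\tau_u|\le\theta$.
\item In each cluster, all but at most $\theta n'$ variables are \emph{frozen}, that is, constant on the cluster.
\end{enumerate}
\end{definition}

The partition is unique, and adding clauses of any length keeps a formula clustered. Let $\chi_u(\gamma)$ be the value of $u$ if it is frozen in $\gamma$, and $0$ otherwise. Then
\begin{equation}\label{eq:overlap}
\bigl|\avg_u\chi_u(\gamma)\chi_u(\gamma')\bigr|\le3\theta\qquad(\gamma\ne\gamma').
\end{equation}
We define $N_y(s)$ as in the overview, and set it to $0$ if the formula is not clustered. The next two lemmas hold at every density in $[2^k\ln2-3,2^k\ln2]$. We prove them in Section~\ref{sec:random}.

\begin{lemma}\label{lem:clustered}
The formula $\Phi$ is clustered with probability $1-e^{-\Omega(n)}$.
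\end{lemma}

\begin{lemma}\label{lem:jump}
Let $0<y\le2$, let $s$ be real, and put $F=\ln(e^L+N_y(s))$. For a random clause $c$, any variable $v$ and any $J>0$, both $\Pr(F(\Phi)-F(\Phi+c)\ge J)$ and $\Pr(F(\Phi-v)-F(\Phi)\ge J)$ are at most $C_kJ^{-k/10}$.
\end{lemma}

Substituting the frozen values of a cluster $\gamma$ into the formula leaves a residual formula on at most $\theta n'$ variables. By (ii), all solutions of the residual formula belong to $\gamma$. So $\gamma$ is the product of the solution sets of the connected \emph{components} of the residual formula.

We record the state of $u$ in $\gamma$ by a \emph{mark} $\xi_u(\gamma)$. The mark of a frozen variable is its value. It has size $0$ and entropy $e=0$, and its marginal $p$ is the point mass at that value. The mark of a non-frozen variable is the triple $(\ell,p,e)$. Here the size $\ell$ is the number of variables in its component, $p$ is its marginal in $\gamma$, and $\ell e$ is the logarithm of the number of solutions of the component. Thus $0\le e\le\ln2$ and
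\begin{equation}\label{eq:entropy}
S_\gamma=\sum_ue_u(\gamma).
\end{equation}
All marks of size greater than $L$ are replaced by a single mark $\infty$, with the convention $p(+1)=p(-1)=0$; in \eqref{eq:entropy} we keep the true entropy. Let $\Xi^\circ$ consist of $\infty$ and all triples that arise from CNF formulas on at most $L$ variables, and let $\Xi=\{\pm1\}\cup\Xi^\circ$. Note that $|\Xi|\le e^{CL}$.

\section{Adding a variable}\label{sec:star}

From now on $y\in[y_0,1]$. The \emph{star} of $v$ is the set of clauses containing $v$, and $d$ is their number. Those containing $\neg v$ form \emph{side $+$}, since they constrain the choice $v=+1$. The others form \emph{side $-$}. Apart from $v$, each clause has $k-1$ \emph{slots}, and slot $x$ holds a literal on a variable $u_x$.

Suppose that every slot has a mark. Let $p_x$ be the probability that the literal in slot $x$ is true under the marginal of its mark. A clause is \emph{open} if none of its literals is frozen to true, and \emph{blocked} if all of them are frozen to false. A slot is \emph{active} if it is non-frozen and its clause is open. Put
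\[
Y_c=1-\prod_{x\in c}(1-p_x),\qquad A_\pm=\prod_{c\text{ on side }\pm}Y_c,\qquad X=A_++A_-.
\]
Let $I_\pm$ be the indicator that no clause on side $\pm$ is blocked, and $O_\pm$ the indicator that none is open. Let $\Act$ be the indicator that some slot is active.

For $X>0$ we define a \emph{root mark}. It is $\pm1$ if $A_\mp=0$. Otherwise it is given by
\[
\ell=1+\sum_{x\text{ active}}\ell_x,\qquad p(\pm1)=A_\pm/X,\qquad \ell e=\ln X+\sum_{x\text{ active}}\ell_xe_x.
\]
As before, we replace it by $\infty$ if $\ell>L$, but keep the value of $e$. If $A_+A_->0$ and an active slot has mark $\infty$, the root mark is $\infty$ and $e=0$.

A cluster $\gamma$ of $\Phi-v$ gives slot $x$ the mark $\xi_{u_x}(\gamma)$. Let $\calE_1$ be the set of clusters in which two active slots with finite marks lie in the same component. Let $\calE_2$ be the set in which an active slot has mark $\infty$, and put $\calE=\calE_1\cup\calE_2$.

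\begin{observation}\label{obs:cavity}
Suppose that $\Phi$ and $\Phi-v$ are clustered. The solutions of $\Phi$ that extend a cluster $\gamma$ of $\Phi-v$, if there are any, form one cluster. Write their number as $X^*|\gamma|$. Then $X^*\le I_++I_-$, and $v$ can be non-frozen only if $I_+I_-=1$. If $\gamma\notin\calE_1$ then $X^*\ge X$. If $\gamma\notin\calE$ then $X^*=X$, the variable $v$ receives the root mark and its entropy, and at most $kdL$ other marks change.
\end{observation}

Indeed, distinct components are independent, and our convention for $\infty$ only ignores some literals. If $\gamma\notin\calE$ and $v$ can take both values, each active component is unconstrained under one of them, so none of its variables becomes frozen.

\subsection{Messages}

A \emph{message} is a pair $(\rho,h)$, where $|h|\le\ln n$ and $\rho$ is a distribution on $\Xi\setminus\{\infty\}$ with $\rho(p(\pm1)^y)\ge e^{-|h|}/4$. We usually denote it by $\rho$. The \emph{neutral} message $\rho_\circ$ is uniform on $\{\pm1\}$ and has $h=0$. Define
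\begin{gather*}
w=(4e^{|h|})^\beta,\qquad \dev=\norm{\rho-\rho_\circ}+\min\{1,|h|\},\\
\Delta(\rho,\rho')=(w+w')\bigl(\norm{\rho-\rho'}+\min\{1,|h-h'|\}\bigr).
\end{gather*}
We have $1\le w\le(4n)^\beta\lesssim1$. Separating the cases in which the minima equal $1$ shows that
\begin{equation}\label{eq:metric}
|w-w'|\le\Delta,\qquad w'\dev'\le2w\dev+4\Delta,\qquad \Delta\le C(w\dev+w'\dev').
\end{equation}
A family $(\rho_u)$ of messages has \emph{spread} $(\avg_u(w_u\dev_u)^{q_0})^{1/q_0}$. It is \emph{calm} if its spread is at most $\lambda^4$.

For the rest of this section, fix a family of spread at most $2\lambda^4$ on the variables other than $v$. Only the star is random. We write $\rho(\cdot)$ for expectation when the slots have independent marks with laws $\rho_{u_x}$. Let $o_x$ be the probability that the literal in slot $x$ is not frozen to true. Let $a_c$ and $b_c=\prod_{x\in c}o_x$ be the probabilities that $c$ is blocked and open, respectively. Put
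\[
z_c=\rho(Y_c^y),\quad W_\pm=\rho(A_\pm^y)=\prod_{c\text{ on side }\pm}z_c,\quad W=\rho(X^y),\quad \pi=\frac{\rho(I_+I_-)}W,\quad \Omega=\prod_cz_c^{-\beta}.
\]
Since $Y_c\ge p_x$ for every $x\in c$, we have $z_c\ge w_{u_x}^{-1/\beta}$. Hence
\begin{equation}\label{eq:z}
1-b_c\le z_c\le1-a_c,\qquad z_c^{-3}\le\prod_{x\in c}w_{u_x},\qquad \max\{W_+,W_-\}\le W\le W_++W_-.
\end{equation}

The \emph{raw update} $\hat\rho$ is the law of the root mark after reweighting by $X^y/W$. It satisfies $\hat\rho(\Xi^\circ)\le2\pi$. The \emph{update} is obtained by moving the mass of $\infty$ equally to $+1$ and $-1$, and attaching $h=\ln(W_+/W_-)$. If $|h|>\ln n$ we \emph{clip}, and take the neutral message as the update. In the unclipped case the mean of $p(\pm1)^y$ is at least $W_\pm/(2W)\ge e^{-|h|}/4$, so the update is a message. Its weight $w$ is at most $2\Omega$.

\subsection{Expanding around the messages}

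We compare $\rho(\cdot)$ with another signed measure $\mu$ on the marks of the slots. This will be either a signed measure on clusters, or the product measure given by a second family of messages. For a set $T$ of slots let
\[
M_T=\mu\Bigl(\bigotimes_{x\in T}(\one_{\xi_x}-\rho_{u_x})\Bigr),
\]
where $\one_\xi$ is the point mass at $\xi$. This depends only on the variables $u_T$ in these slots. For any function $F$ of the marks,
\begin{equation}\label{eq:expand}
\mu(F)=\mu(1)\rho(F)+\sum_{T\ne\emptyset}(M_T\otimes\rho_{T^c})(F).
\end{equation}
Call $F$ \emph{local} if it depends only on which clauses are open and on the marks in those clauses. We bound such functions using the two envelopes
\[
E_0=\frac{I_+}{W_+}+\frac{I_-}{W_-},\qquad E_1=\frac{I_+I_-}W+\pi E_0.
\]
Let $H$ be the set of clauses meeting $T$, and let $E_i^H$ be $E_i$ with the clauses of $H$ ignored in the indicators $I_\pm$ (but not in $W_\pm,W,\pi$). If $F$ is local and $|F|\le E_i$, then
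\begin{equation}\label{eq:term}
|(M_T\otimes\rho_{T^c})(F)|\le\Gamma_i(T)\norm{M_T},\qquad\text{where }\ \Gamma_i(T)=\rho(E_i^H)\prod_{c\in H}\Bigl(2\prod_{x\in c\setminus T}o_x\Bigr).
\end{equation}
To see this, let $P_cF$ be $F$ evaluated with $c$ not open. Since $M_T$ sums to zero in each coordinate, we may replace $F$ by $\prod_{c\in H}(1-P_c)F$. This function is bounded by $2^{|H|}E_i^H$ and vanishes unless every clause of $H$ is open.

Below, sums over $T$ are restricted to $1\le|T|\le k\ln n$, which loses nothing when $d\le\ln n$. For symmetric functions $g_j\ge0$ of $j$ variables and $q\in\{2,q_0\}$, put
\[
a(g)=\sum_{1\le j\le k\ln n}k^{2j}\,\norm{w_{u_1}\cdots w_{u_j}\,g_j(u_1,\dots,u_j)}_q.
\]
We write $a(\mu)$ when $g_{|T|}=\norm{M_T}$. Let $D_\pm$ be the sum over $T$ in \eqref{eq:expand} for $F=A_\pm^y/W_\pm$.

\begin{lemma}\label{lem:star}
Let $q\in\{2,q_0\}$, let $i\in\{0,1\}$, and put $\kappa_0=\sqrt k\,2^{-k/2}$.
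\begin{enumerate}[(a)]
\item We have $\norm{\Omega\rho(E_i)}_q\le C2^{-ik}$ and $\norm{\Omega\sum_T\Gamma_i(T)g_{|T|}(u_T)}_q\le C2^{-ik}a(g)$.
\item We have $\norm{\Omega\ln(W_+/W_-)}_q\le C\kappa_0$ and $\norm{\Omega(D_+-D_-)}_q\le C\kappa_0a(\mu)$.
\item If $a(\mu)\le\lambda$, then $\norm{\Omega\one\{\max_\pm|D_\pm|>1/2\}}_q\le C\kappa_0a(\mu)$.
\item With $\chi$ evaluated at the root mark, $\norm{\Omega\one\{d\le\ln n\}\,\mu(X^y(\chi-\hat\rho(\chi)))/W}_q\le C\kappa_0a(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A message with $\dev\le1/k$ has $w=1+O(1/k)$ and gives each of $\pm1$ probability $\frac12+O(1/k)$. The other messages contribute at most $(2k\lambda^4)^{q_0}$ to $\avg_uw_u^{q_0}$. So a random slot satisfies
\[
\Ex[o^jw^{j'}]=2^{-j}(1+O(1/k))\qquad(0\le j,j'\le q_0).
\]
The joint law of the slots of a clause has density at most $1+O_k(1/n)$ with respect to independent slots. It follows that $\Ex a_c$ and $\Ex b_c$ both equal $2^{1-k}(1+O(1/k))$, and by \eqref{eq:z} that $\Ex[b_c^2z_c^{-3q}]=O(4^{-k})$. Expanding to first order when $b_c\le1/2$, and using the last bound otherwise, we get
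\begin{equation}\label{eq:clause}
\Ex\bigl[\bigl((1-a_c)^jz_c^{-j'-\beta}\bigr)^q\bigr]=1-q(j-j')2^{1-k}+O(2^{-k}/k)\qquad(j,j'\in\{0,1,2\}).
\end{equation}

(a) Using $W\ge W_\pm$, bound $\Omega\Gamma_i(T)$ by a sum of at most three products over clauses. A clause in $H$ contributes at most $2z_c^{-3}\prod_{x\in c\setminus T}o_x$. A clause outside $H$ contributes a factor as in \eqref{eq:clause}, with $j=j'$ on one side and $j=j'+i$ on the other. Its side is uniform, so this factor has $L^q$ norm $b=1-i2^{-k}+O(2^{-k}/k)$. Given $d$, the clauses are independent. Each product, multiplied by $g_{|T|}(u_T)$, therefore has norm at most
\[
b^{\,d-|H|}\prod_{c\in H}\bigl(C2^{-k}2^{|T\cap c|}\bigr)\cdot\norm{w_{u_1}\cdots w_{u_{|T|}}g_{|T|}}_q.
\]
The last norm is at most $k^{-2|T|}a(g)$. The sum of $C2^{-k}(2/k^2)^{|U|}$ over the non-empty subsets $U$ of a clause is $O(2^{-k}/k)$. Minkowski's inequality thus bounds the sum over $T$ by $(b+O(2^{-k}/k))^da(g)$. Since $d$ is Poisson with mean $k2^k\ln2+O(k)$, this has $L^q$ norm at most $C2^{-ik}a(g)$. The case $H=\emptyset$ gives the bound on $\rho(E_i)$.

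(b), (c) Reweighting the star by $\Omega^q$ gives the Poisson process whose intensity is multiplied by $z_c^{-q\beta}$. By \eqref{eq:clause}, the normalising constant lies in $[1,C]$ and the new total intensity is at most $k2^k$. The two sides are still symmetric, so $\ln(W_+/W_-)$ and $D_+-D_-$ have mean zero. Adding a clause changes the former by at most $b_c/z_c$, which has norm $O(2^{-k})$.

The function $A_\pm^y/W_\pm$ is a product of factors of mean $1$ under $\rho$. Hence its term for $T$ in \eqref{eq:expand} does not depend on the clauses outside $H$, and is bounded by the corresponding term of
\[
\Sigma=\sum_T\norm{M_T}\prod_{c\in H}\Bigl(2z_c^{-1}\prod_{x\in c\setminus T}o_x\Bigr).
\]
Adding a clause changes $D_\pm$ and $\Sigma$ only by terms that meet this clause. The computation in (a) gives $\Ex\Sigma\le Ca(\mu)$ and $\norm{\nabla_c\Sigma}_q\le C2^{-k}a(\mu)$. Now \eqref{eq:poincare} gives (b), and also $\norm{\Sigma-\Ex\Sigma}_q\le C\kappa_0a(\mu)$. In (c) we have $\Ex\Sigma\le1/4$, so the indicator is at most $4|\Sigma-\Ex\Sigma|$.

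(d) Put $\bar\chi=\hat\rho(\chi)$. We can write $X^y(\chi-\bar\chi)=(1-\bar\chi)A_+^y-(1+\bar\chi)A_-^y+G$, where $G$ is local and $|G|\le4I_+I_-$. The left-hand side has mean zero under $\rho$, so $(1+\bar\chi)W_-=(1-\bar\chi)W_++\rho(G)$. Therefore
\[
\frac{X^y(\chi-\bar\chi)}W=\frac{(1-\bar\chi)W_+}W\Bigl(\frac{A_+^y}{W_+}-\frac{A_-^y}{W_-}\Bigr)+\frac1W\Bigl(G-\rho(G)\frac{A_-^y}{W_-}\Bigr).
\]
The first part has $\mu$-integral at most $2|D_+-D_-|$ in absolute value. The second is local, has mean zero under $\rho$, and is bounded by $4E_1$. Apply (b) to the first, and \eqref{eq:term} and (a) to the second.
\end{proof}

\section{The message recursion}\label{sec:messages}

\begin{lemma}\label{lem:update}
Let $(\rho_u)$ and $(\rho'_u)$ have spread at most $2\lambda^4$, and let $\rho_v,\rho'_v$ be their updates through the same random star. Each update is clipped with probability at most $C_kn^{-3q_0}$. Moreover $\norm{w_v\dev_v}_{q_0}\le\kappa$, and
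\[
\norm{\Delta(\rho_v,\rho'_v)}_q\le\kappa\norm{\Delta(\rho_u,\rho'_u)}_q+n^{-2}\qquad(q\in\{2,q_0\}).
\]
\end{lemma}

\begin{proof}
The first claim follows from $e^{|h|}\le\prod_cz_c^{-1}$, \eqref{eq:z} and Markov's inequality. The second follows from $\dev_v\le C(|\ln(W_+/W_-)|+\pi)$ and Lemma~\ref{lem:star}(a),(b).

For the third, let $\mu$ be the product of the messages $\rho'_u$, so that $M_T=\bigotimes_{x\in T}(\rho'_{u_x}-\rho_{u_x})$. By \eqref{eq:metric}, the input distance is at most $C\lambda^4$, so $a(\mu)\le2k^2\norm{\Delta(\rho_u,\rho'_u)}_q\le\lambda$. Clipping and the event $d>\ln n$ contribute at most $n^{-2}$. The event $\max|D_\pm|>1/2$ is covered by Lemma~\ref{lem:star}(c). Otherwise $\mu(X^y)\ge W/4$ and $|h_v-h'_v|\le2|D_+-D_-|$, and for every function $\varphi$ of the root mark,
\[
|\hat\rho'(\varphi)-\hat\rho(\varphi)|\le4\,|\mu(X^y(\varphi-\hat\rho(\varphi)))|/W.
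\]
For $\varphi=\chi$ we use Lemma~\ref{lem:star}(d). If $|\varphi|\le1$ and $\varphi$ is supported on $\Xi^\circ$, then $X^y|\varphi-\hat\rho(\varphi)|/W\le CE_1$, and \eqref{eq:term} applies uniformly in $\varphi$. These functions control $\norm{\hat\rho-\hat\rho'}$, and moving the mass of $\infty$ does not increase this distance. This bounds the part of $\Delta$ with weight $w_v\le2\Omega$ by $C\kappa_0a(\mu)$. Exchanging the two families bounds the other part.
\end{proof}

Let $\rho^0(\Phi)$ be the neutral family. To define $\rho^{r+1}(\Phi)$, form for each $v$ the update of $\rho^r(\Phi-v)$ through the star of $v$. If the resulting family is not calm, \emph{reset} it to the neutral family. The messages used in the analysis are $\rho_u(\Phi)=\rho^R_u(\Phi)$, and they are always calm.

The algorithm uses the \emph{plain} messages $\rho_u^{\mathrm{pl}}$, defined by the same depth-$R$ recursion without clipping or resetting. Let
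\[
\bar e(y)=\Ex\rho^{\mathrm{pl}}_u(e),\qquad \zeta=\avg_u\rho_u(e)-\bar e(y),
\]
where the expectation is for $n$ variables. The function $\bar e$ is continuous by dominated convergence.

\begin{lemma}\label{lem:reset}
For $r\le R+1$, the family $\rho^r(\Phi)$ is reset with probability at most $n^{-19}$. Also, $\Pr(\rho_u\ne\rho^{\mathrm{pl}}_u)\le n^{-13}$.
\end{lemma}

\begin{proof}
Let $\bar\rho^r$ be defined with clipping but without resetting, and let $r_0=\lfloor\log_2n/(20k)\rfloor$. We first show by induction on $r\le r_0$ that $\bar\rho^r$ has spread at most $\lambda^4/4$, except with probability $n^{-10q_0}$. Let $V$ be the $q_0$th power of the spread. Lemma~\ref{lem:update} and the induction hypothesis give $\Ex V\le\kappa^{q_0}+o(1)$. A new clause affects only messages within distance $r_0$, and $(k^22^k)^{r_0}\le n^{1/15}$. So \eqref{eq:poincare} gives $\norm{V-\Ex V}_q\le C(k,q)n^{-1/3}$ for every $q$. Markov's inequality completes the induction.

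Now let $r'=\min\{r,r_0\}$, and compare $\rho^{r-r'+j}$ with $\bar\rho^j$ for $j=0,\dots,r'$. Measure their distance by $(\avg_u\Delta^{q_0})^{1/q_0}$. Suppose that $\bar\rho^j$ has spread at most $\lambda^4/4$. By \eqref{eq:metric}, a reset occurs only if the distance before it is at least $\lambda^4/8$, and the distance after it is at most $C\lambda^4$. So resetting multiplies the distance by at most $C$. By Lemma~\ref{lem:update}, each step multiplies the $L^{q_0}$ norm of the distance by at most $C\kappa$ and adds $O(n^{-2})$.

The initial distance is $0$ if $r\le r_0$, and at most $C\lambda^4$ otherwise. So the final distance, before any reset, has norm at most $C_kn^{-1/50}$. By Markov's inequality, a reset has probability at most $C_kn^{-20}$.

Finally, if $P_r$ is the probability that a depth-$r$ message differs from its plain version, then $P_r\le2n^{-19}+k^22^kP_{r-1}$. Since $(k^22^k)^R\lesssim n^5$, the last claim follows.
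\end{proof}

\begin{lemma}\label{lem:stable}
Let $\hat\rho$ be the raw update of $\rho(\Phi-v)$ through the star of $v$.
\begin{enumerate}[(a)]
\item Both $\norm{\rho_v(\Phi)-\hat\rho}$ and $\rho_v(\Phi)(e)-\hat\rho(e)$ have $L^2$ norm $\lesssim n^{-2}$, and $\Pr(w_v>4\Omega)\lesssim n^{-4}$. Also, $\bar e(y)\le C2^{-k}$.
\item For $u\ne v$, we have $\norm{\Delta(\rho_u(\Phi),\rho_u(\Phi-v))}_2\lesssim n^{-1/2}$.
\item We have $\norm{\zeta}_2\lesssim n^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:reset}, resets add only $O(n^{-2})$ to each use of Lemma~\ref{lem:update} with $q=2$.

(a) Applying that lemma $R$ times gives $\norm{\Delta(\rho_v^{R+1},\rho_v^R)}_2\lesssim n^{-2}$. This implies the bound on $w_v$. It remains to bound $\hat\rho(\infty)$. We show by induction on $r$ that $\norm{w_u\rho^r_u(\text{size}>\ell)}_2\le\ell^{-k/20}$ for $0<\ell\le L$.

A root mark of size greater than $\ell\ge2$ requires $I_+I_-=1$ and, for some $j\ge1$, a set of $j$ active slots of which one has size greater than $\ell/(2j)$. By Lemma~\ref{lem:star}(a) and calmness, the raw update satisfies
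\[
\norm{\Omega\,\hat\rho(\text{size}>\ell)}_2\le C2^{-k}\sum_{j\ge1}jk^{2j}\lambda^{4(j-1)}(2j/\ell)^{k/20}+n^{-\omega(1)}\le\tfrac12\ell^{-k/20},
\]
where we used $(2j)^{k/20}\le\lambda^{-j}$. For $\ell<2$, use $\norm{\Omega\pi}_2\le C2^{-k}$. This completes the induction and gives $\norm{\hat\rho(\infty)}_2\le n^{-5}$. The bound on $\bar e(y)$ follows from $\hat\rho(e)\le2\pi$.

(b) The variables $u$ and $v$ are adjacent with probability $O_k(1/n)$. Otherwise $u$ has the same star in both formulas, and Lemma~\ref{lem:update} applies to the messages of $\Phi-u$ and $\Phi-u-v$. So the distance at depth $r$ is at most $\kappa$ times the distance at depth $r-1$, plus $\delta$.

(c) Add a random clause $c$. Put $\Delta_u^r=\Delta(\rho^r_u(\Phi),\rho^r_u(\Phi+c))$ and $K_{r,j}=\norm{\Delta_u^r\one\{\dist(u,c)\ge j\}}_2$. As in (b), $K_{r,0}\lesssim n^{-1/2}$. If $\dist(u,c)\ge j\ge1$, then all neighbours of $u$ have distance at least $j-1$ from $c$ in $\Phi-u$. We may therefore make the two input families agree at all closer variables before applying Lemma~\ref{lem:update}. This gives $K_{r,j}\le\kappa K_{r-1,j-1}+O(n^{-2})$, and so $K_{R,j}\lesssim\kappa^jn^{-1/2}+n^{-2}$.

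Except with negligible probability, for each $j\le R$ at most $\min\{n,n^{1/k}(k^22^k)^j\}$ variables have distance $j$ from $c$. Applying Cauchy--Schwarz at each distance,
\[
\norm{\avg_u\Delta^R_u}_2\lesssim\frac1n\sum_{j<R}(\kappa^2k^22^k)^{j/2}+n^{-2}\lesssim\frac{k^{4R}}n\lesssim\frac1n.
\]
By \eqref{eq:poincare}, $\avg_u\rho_u(e)$ has standard deviation $\lesssim n^{-1/2}$. By (b) and Lemma~\ref{lem:reset}, its mean is within $\delta$ of $\bar e(y)$ for every permitted $n'$.
\end{proof}

\section{Analysis of the messages}\label{sec:analysis}

For a level $s$, let $\psi(S)=\min\{1,e^{y(S-s)}\}$, and let $\nu(\gamma)=\psi(S_\gamma)/N_y(s)$ be the corresponding distribution on clusters. We measure the effect of the cap by
\[
\omega(S)=\frac{2^y-\psi(S+\ln2)/\psi(S)}{2^y-1},\qquad \eta=\nu(\omega).
\]
The function $\omega$ is non-decreasing. It equals $0$ for $S\le s-\ln2$ and $1$ for $S\ge s$. Considering $X\le1$ and $X\ge1$ separately gives
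\begin{equation}\label{eq:cap}
\bigl|\psi(S+\ln X)/\psi(S)-X^y\bigr|\le\omega(S)\qquad(0<X\le2).
\end{equation}
Also, for almost every $s$,
\begin{equation}\label{eq:slope}
y(1-\eta)\le-\frac{d}{ds}\ln N_y(s)\le y.
\end{equation}

\subsection{Joint moments}

Put $\phi_u(\gamma)=w_u(\one_{\xi_u(\gamma)}-\rho_u)$. For a signed measure $\mu$ on clusters and $0\le i\le j$, define
\[
m_{j,i}(\mu)=\Biggl(\avg_{u_1,\dots,u_j}\Biggl[\sum_{\tau\in(\Xi^\circ)^i}\Bigl|\mu\Bigl(\prod_{l\le i}\phi_{u_l}(\{\tau_l\})\prod_{l>i}\phi_{u_l}(\chi)\Bigr)\Bigr|\Biggr]^2\Biggr)^{1/2}.
\]
A measure on $\Xi$ of total mass zero is determined by its integral of $\chi$ and its restriction to $\Xi^\circ$. Decomposing each coordinate in this way shows that, for $q=2$,
\begin{equation}\label{eq:amu}
a(\mu)\le\sum_{1\le j\le k\ln n}(3k^2)^j\max_im_{j,i}(\mu).
\end{equation}
We begin with a crude bound that holds for every formula.

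\begin{lemma}\label{lem:apriori}
Suppose that the formula is clustered, that $N_y(s)\ge e^{B/2}$ and that $|\mu|\le C\nu$. Then $m_{j,i}(\mu)\le(C\lambda^2)^j\norm{\mu}+e^{-B/5}$ for all $j\le(k+1)\ln n$.
\end{lemma}

\begin{proof}
By \eqref{eq:overlap} and calmness, the kernel $\avg_u\phi_u(\gamma)(\chi)\,\phi_u(\gamma')(\chi)$ has absolute value at most $C\theta+C\avg_uw_u^2\dev_u\le C\lambda^4$ when $\gamma\ne\gamma'$. It is at most $C$ when $\gamma=\gamma'$. Expanding the square and using $\nu(\gamma)\le e^{-B/2}$ gives
\[
m_{j,0}(\mu)\le(C\lambda^2)^j\norm{\mu}+C^{j+1}e^{-B/4}.
\]
For $i>0$, split each of the first $i$ factors into its point mass and its message. A message factors out, and contributes $\norm{w_u\rho_u(\Xi^\circ)}_2\le\lambda^4$. For the point masses, fix their variables and marks, and apply the last display to the restriction of $\mu$ to the clusters with those marks. Summing over the marks leaves the $|\mu|$-mass of the clusters in which all these variables are non-frozen. In every cluster, $\norm{w_u\one\{u\text{ is non-frozen}\}}_2\le2\sqrt\theta+\lambda^4\le C\lambda^2$. Minkowski's inequality now gives the main term. The additive terms sum to at most $(Cn^\beta|\Xi|)^{j+1}e^{-B/4}\le e^{-B/5}$.
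\end{proof}

The proof treats the positions separately. It therefore also applies, for a measure on the clusters of $\Phi$, when some positions use the marks and messages of $\Phi$ and the others use those of $\Phi-v$.

We will need the sharper estimates on two different families of events. A \emph{scheme} is a family of events $\calG_s^t$, increasing in $t\le\ln^2n$, where $s$ ranges over at most $n$ levels and the following conditions hold.
\begin{enumerate}[(G1)]
\item On $\calG_s^t$ the formula is clustered and $N_y(s)\ge e^{B/2}$.
\item $\Pr(\Phi\in\calG_s^t,\ \Phi-v\notin\calG_s^{t+1})\le n^{-4}$.
\item For each formula and each $t$, the number of levels $s$ at which $\calG_s^t$ holds is $\lesssim1$.
\end{enumerate}
For a quantity $V=V_s$, put
\[
\loc{V}_t=\max_{|n'-n|\le t}\Bigl(\sum_s\Ex\bigl[\one_{\calG_s^t}V_s^2\bigr]\Bigr)^{1/2}.
\]
Fix an $n^{-1/2}$-Lipschitz function $f\colon\mathbb R\to[-1,1]$, and let $f\nu$ be the measure $f(S_\gamma)\nu(\gamma)$. The two quantities to be bounded are
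\[
x_t=\loc{\eta}_t,\qquad \eps_t=\max_{\mu\in\{\nu,f\nu\}}\ \max_{1\le j\le\ln n}\ \max_{0\le i\le j}\ \lambda^{-j}k^{10\min\{i,1\}}\loc{m_{j,i}(\mu)}_t.
\]
Both are $\lesssim1$ by Lemma~\ref{lem:apriori}. For $\ln n<j\le(k+1)\ln n$, the same lemma bounds the expression in the last maximum by $1/n$. In particular, \eqref{eq:amu} gives
\begin{equation}\label{eq:aeps}
\loc{a(\nu)}_t+\loc{a(f\nu)}_t\le Ck^2\lambda\eps_t+\delta.
\end{equation}

\subsection{The recursion for the errors}

In this subsection, $\nu,\eta,\rho$ and $S$ refer to $\Phi-v$, and primed symbols refer to $\Phi$. In the norm $\loc{\cdot}_t$ of a function of $\Phi-v$ and the star, the event and the number of variables refer to $\Phi-v$. By Observation~\ref{obs:cavity},
\[
\nu'=\frac{r\nu}{\nu(r)},\qquad\text{where }\ r=\frac{\psi(S+\ln X^*)}{\psi(S)}\le I_++I_-.
\]
Let $\Bad$ be the event that $d>\ln n$, or $\nu(\calE_1)>W/8$, or $\max_\pm|D_\pm|>1/2$ for $\mu=\nu$. Outside $\calE_1$ we have $r\ge\max_\pm A_\pm^y$. Hence
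\begin{equation}\label{eq:denominator}
\nu(r)\ge W/8\qquad\text{outside }\Bad.
\end{equation}

\begin{lemma}\label{lem:exceptions}
For every scheme and $i\in\{0,1\}$,
\begin{align*}
\loc{\Omega\,\nu(\one_\calE E_i)}_t&\le C2^{-ik}k^{-8}\lambda\eps_t+\delta,&
\loc{\Omega\one_\Bad}_t&\le\kappa\lambda\eps_t+\delta,\\
\loc{\Omega\,\nu(\omega\Act E_i)}_t&\le C2^{-ik}k^2\lambda^2x_t+\delta,&
\loc{\Omega\,\nu(\omega E_1)}_t&\le C2^{-k}x_t+\delta.
\end{align*}
\end{lemma}

\begin{proof}
Let $w_\star$ be the product of the weights of all slots, so that $\norm{w_\star}_2\le C_k$. By \eqref{eq:z}, both $\Omega E_i$ and $\Omega/W$ are at most $Cw_\star$. In a fixed cluster, two given slots lie in the same component of size at most $L$ with probability $O(L/n)$, and their two weights are $\lesssim1$. So, given $\Phi-v$,
\begin{equation}\label{eq:collision}
\norm{w_\star\nu(\calE_1)}_2\lesssim n^{-1/2}.
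\end{equation}
Lemma~\ref{lem:apriori} gives $a(\nu)\le Ck^2\lambda^2\le\lambda$. The bound for $\Bad$ thus follows from Lemma~\ref{lem:star}(c), \eqref{eq:aeps} and \eqref{eq:collision}.

For $\calE_2$, apply \eqref{eq:expand} to $E_i\one\{x\text{ is active with mark }\infty\}$ and sum over the slots $x$. Messages give no mass to $\infty$, so only sets $T$ containing $x$ contribute. In \eqref{eq:term} we may restrict $M_T$ to $\xi_x=\infty$. Lemma~\ref{lem:star}(a) then gives the bound
\[
C2^{-ik}\sum_jj(3k^2)^j\max_{i'\ge1}\loc{m_{j,i'}(\nu)}_t+\delta\le C2^{-ik}k^{-8}\lambda\eps_t+\delta.
\]

For the remaining bounds, apply \eqref{eq:expand} to $\mu=\omega\nu$. Its mass is $\eta$, and $a(\mu)\le Ck^2\lambda^2\eta+n^{-\omega(1)}$ by Lemma~\ref{lem:apriori}. Also $\rho(\Act E_i)\le\sum_x\Gamma_i(\{x\})\rho_{u_x}(\Xi^\circ)$. Both bounds now follow from \eqref{eq:term} and Lemma~\ref{lem:star}(a).
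\end{proof}

\begin{lemma}\label{lem:recursion}
For every scheme, $\eps_t\le\frac14\eps_{t+1}+k^{13}\lambda x_{t+1}+\delta$.
\end{lemma}

\begin{proof}
We bound $\loc{m_{j,i}(f\nu')}_t$ for the formula $\Phi$; the case $f=1$ is included. By symmetry we may take $u_1=v$. Put $i'=\min\{i,1\}$. Define the \emph{root factor} to be $\chi'_v-\rho'_v(\chi)$ if $i=0$, and the vector $(\one\{\xi'_v=\tau\}-\rho'_v(\tau))_{\tau\in\Xi^\circ}$, with its $\ell^1$ norm, if $i\ge1$.

Our quantity is $w'_v$ times a moment, at $u_2,\dots,u_j$, of the measure $f(S')\nu'$ multiplied by the root factor. By Lemma~\ref{lem:apriori}, changing this measure by $V$ in total variation changes the quantity by at most $(C\lambda^2)^{j-1}w'_vV$, up to a negligible term. We call the norm of $w'_vV$ the \emph{cost} of the change.

\emph{Step 1.} By (G2) and Lemma~\ref{lem:stable}(a), at cost $\delta$ we may assume that $\Phi-v\in\calG_s^{t+1}$ and $w'_v\le4\Omega$, and replace $\rho'_v$ by $\hat\rho$ in the root factor. At cost $C\kappa\lambda\eps_{t+1}+\delta$ we discard the event $\Bad$. Now \eqref{eq:denominator} holds.

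\emph{Step 2.} We discard the clusters in $\calE$. The root factor is bounded by $2$ if $i=0$, and by $I_+I_-+2\pi$ if $i\ge1$. So $V\le C\nu(\one_\calE E_{i'})$, and the cost is $C2^{-i'k}k^{-8}\lambda\eps_{t+1}+\delta$.

\emph{Step 3.} We replace $\phi'_u$ by $\phi_u$ in positions $2,\dots,j$, one at a time, setting $\phi_v=0$. For $u\ne v$, \eqref{eq:metric} gives
\[
\norm{\phi'_u-\phi_u}\le C\Delta(\rho'_u,\rho_u)+Cn^\beta\one\{\xi'_u\ne\xi_u\}.
\]
In each remaining cluster at most $kL\ln n$ marks change. Fix the variable in the position being replaced, and apply Lemma~\ref{lem:apriori} to the other $j-2$ positions. Then average over that variable using Minkowski's inequality and Lemma~\ref{lem:stable}(b). Altogether, this step changes the quantity by at most $(j-1)(C\lambda^2)^{j-2}\delta$.

\emph{Step 4.} We replace $f(S')$ by $f(S)$. Since $|\ln X|\le L\ln n$ when $X>0$, this costs $\delta$. Next we replace $r$ by $X^y$. They agree when $X\in\{0,1\}$, and otherwise $\Act=1$ or $I_+I_-=1$. By \eqref{eq:cap}, $V\le C\nu(\omega(\Act E_0+E_1))$, so this costs $Ck^2\lambda^2x_{t+1}+\delta$. Finally we restore the clusters in $\calE$, using their formal values of $X$ and of the root mark. This has the same cost as Step 2.

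What remains is at most $32\Omega/W$ times a moment of the measure $X^yf\nu$ multiplied by the root factor. The product of $X^y$ and the root factor has mean zero under $\rho$. Fix $u_2,\dots,u_j$ and absorb their factors into the signed measure $\mu$ of Section~\ref{sec:star}. If $i=0$, apply Lemma~\ref{lem:star}(d). If $i\ge1$, apply \eqref{eq:term} with envelope $CE_1$, sum over $\tau_2,\dots,\tau_i$, and apply Lemma~\ref{lem:star}(a). After averaging over $u_2,\dots,u_j$, the moments that appear have order $j-1+|T|$. In both cases we obtain the bound
\[
C\kappa_0\sum_{l\ge1}(3k^2)^l\lambda^{j-1+l}(\eps_{t+1}+1/n)\le\kappa\lambda^j(\eps_{t+1}+1/n).
\]
Multiply all the contributions by $\lambda^{-j}k^{10i'}$, and use $(C\lambda^2)^{j-1}\le\lambda^{j-1}$. The coefficient of $\eps_{t+1}$ is at most $Ck^{10}\kappa+Ck^{-8}\le1/4$, and that of $x_{t+1}$ is at most $Ck^{12}\lambda$. The other terms are $\delta$, uniformly in $j$.
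\end{proof}

\subsection{Large clusters exist}

A large value of $N_y(s)$ could come from many clusters far below level $s$. The next lemma rules this out when $s$ is below $n\bar e(y)$. We detect large clusters by the sum $N_2(s)$, which satisfies $Z\ge e^sN_2(s)$.

\begin{lemma}\label{lem:large}
There is a number $\Lambda$, independent of $y$ and with $L\le\Lambda\lesssim1$, such that the following holds with probability at least $1-n^{-1/k}$. For every integer $s\in[-n/2,\,n\bar e(y)-\Lambda\sqrt n]$ with $e^B\le N_y(s)\le e^{B+1}$, we have $Z(\Phi)\ge e^s$.
\end{lemma}

\begin{proof}
For these integers $s$, let $\calG_s^t$ be the event that
\[
e^{B-t}\le N_y(s)\le e^{B+1+tL}\qquad\text{and}\qquad N_2(s)\le e^{(t+1)L}.
\]
On this event $\eta\le4N_2(s)/N_y(s)\le e^{-B/2}$. Condition (G1) is clear. When both formulas are clustered, deleting a variable reduces $N_y(s)$ by a factor of at most $2$. Together with Lemma~\ref{lem:clustered}, and Lemma~\ref{lem:jump} for $J=L-1$, this gives (G2). The real numbers $s$ satisfying the displayed inequalities form an interval, whose length is at most $2B/y$ by \eqref{eq:slope}. This gives (G3).

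Since $x_t$ is negligible, iterating Lemma~\ref{lem:recursion} gives $\eps_0\lesssim n^{-1/2}$. By \eqref{eq:entropy},
\[
\bigl|\nu(S)/n-\bar e(y)-\zeta\bigr|=\bigl|\avg_u\bigl(\nu(e_u)-\rho_u(e)\bigr)\bigr|\le m_{1,1}(\nu).
\]
On $\calG_s^0$ we have $\nu(S)\le s+2n\eta\le s+1$, so $|\zeta|+m_{1,1}(\nu)\ge\Lambda/(2\sqrt n)$. By Lemma~\ref{lem:stable}(c) and Markov's inequality, $\Pr(\bigcup_s\calG_s^0)\lesssim\Lambda^{-2}$, with constants that do not depend on $\Lambda$. Choose $\Lambda$ so that this is at most $n^{-1/k}$. Outside the union, every $s$ as in the statement has $N_2(s)\ge1$.
\end{proof}

We fix this $\Lambda$ and put $s_-(y)=n\bar e(y)-\Lambda\sqrt n\ln n$.

\subsection{Errors from the cap}

\begin{lemma}\label{lem:cap}
Let $s\ge s_-(y)$, and consider the scheme with the single level $s$ and the events $\calG^t=\{N_y(s)\ge e^{B-2kt}\}$. Then $x_0\lesssim n^{-1/2}$ and $\loc{a(\nu)}_0\lesssim n^{-1/2}$.
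\end{lemma}

\begin{proof}
These events form a scheme by Lemma~\ref{lem:clustered}. Let $f$ equal $1$ above $s_-(y)-\sqrt n$ and $-1$ below $s_-(y)-3\sqrt n$, and be linear in between. Then $f=1$ wherever $\omega>0$, and
\begin{equation}\label{eq:test}
f(S)\,(S/n'-\bar e(y))\ge-\delta\qquad(0\le S\le n').
\end{equation}
Let $\Phi-v$ have the number of variables that attains $x_t$, and use primes for $\Phi$ as before. Let $g'$ be the indicator of $\Phi\in\calG^{t+1}$. We estimate
\[
Q=\Ex\bigl[g'\eta'\,\nu'\bigl(f\cdot(e_v-\rho'_v(e))\bigr)\bigr]
\]
in two ways. By symmetry we may average over $v$. Then \eqref{eq:entropy}, \eqref{eq:test} and Lemma~\ref{lem:stable}(c) give
\begin{equation}\label{eq:Qlower}
Q\ge-\delta x_{t+1}.
\end{equation}

For an upper bound, we make the replacements in Steps 1, 2 and 4 of Lemma~\ref{lem:recursion}, but keep the clusters without active slots separate. For these clusters $X=O_++O_-$, and $r=X^y$ unless $X=2$. If $X=2$, then $e_v=\ln2$ and $X^y-r=(2^y-1)\omega$. In general $|e_v-\hat\rho(e)|\le I_+I_-+2\pi$. So outside $\Bad$, and up to terms of norm $\delta$,
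\[
\nu'\bigl(f\cdot(e_v-\rho'_v(e))\bigr)\le-U+\frac8W\bigl|\nu\bigl(fX^y(e-\hat\rho(e))\bigr)\bigr|+C\nu\bigl((\one_\calE+\omega\Act)E_1\bigr),
\]
where
\[
U=(2^y-1)\,(\ln2-\hat\rho(e))\,\frac{\nu(\omega O_+O_-)}{\nu(r)}\ge0.
\]
Put $z_t=\max\{x_t,\eps_t\}$. We bound the second term by \eqref{eq:term}, Lemma~\ref{lem:star}(a) and \eqref{eq:aeps}. We bound the third term and the probability of $\Bad$ by Lemma~\ref{lem:exceptions}. Since $g'=1$ implies $\Phi-v\in\calG^{t+2}$ except with negligible probability, Cauchy--Schwarz gives
\begin{equation}\label{eq:Qupper}
Q\le-\Ex[g'\eta'U\one_{\Bad^c}]+x_{t+1}\bigl(C2^{-k}k^2\lambda z_{t+2}+\delta\bigr)+(\kappa\lambda z_{t+2}+\delta)^2.
\end{equation}

Now fix $\Phi-v\in\calG^t$ with $\eta\ge1/n$. On each side of the star, the sums of the $a_c$ and of the $b_c$ have mean $k\ln2+O(1)$ and variance $O(k2^{-k})$. Also $\Ex\sum_cb_c^2=O(k2^{-k})$. So with probability at least $0.9$,
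\[
c2^{-k}\le\rho(O_\pm)\le W_\pm\le\rho(I_\pm)\le C2^{-k}.
\]
Recall that $a(\nu)\le Ck^2\lambda^2$ and $a(\omega\nu)\le Ck^2\lambda^2\eta$. We apply \eqref{eq:expand}, Lemma~\ref{lem:star}(a),(c), \eqref{eq:collision} and Markov's inequality. With probability at least $1/2$, the event $\Bad$ does not occur, $\hat\rho(e)\le C2^{-k}$, and
\[
c2^{-k}\le\nu(r)\le C2^{-k},\qquad \nu(\omega O_+)\ge c2^{-k}\eta,\qquad \nu(\omega O_+O_-)\ge c4^{-k}\eta.
\]
For such a star, $U\ge cy2^{-k}\eta$, and $g'=1$ provided that $\Phi$ is clustered. A cluster with $O_+=1$ has $r\ge1$ and $S'\ge S$, so $\eta'\ge\nu(\omega O_+)/\nu(r)\ge c\eta$. Consequently
\[
\Ex[g'\eta'U\one_{\Bad^c}]\ge cy2^{-k}x_t^2-\delta^2.
\]
Combining this with \eqref{eq:Qlower} and \eqref{eq:Qupper} gives $x_t^2\le Ck^2(\lambda/y_0)z_{t+2}^2+\delta z_{t+2}+\delta^2$. Together with Lemma~\ref{lem:recursion}, this yields $z_t\le\frac12z_{t+2}+\delta$. Iterating gives $z_0\lesssim n^{-1/2}$, and \eqref{eq:aeps} completes the proof.
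\end{proof}

For a new clause $c$, define $Y_c$ from its $k$ slots as in Section~\ref{sec:star}. Our prediction of its effect is
\[
P(\Phi,c)=\max\bigl\{\ln\rho^{\mathrm{pl}}(Y_c^y),\,-\ln(4n)\bigr\}.
\]

\begin{lemma}\label{lem:gradient}
Let $s\ge s_-(y)$ and $F=\ln(e^L+N_y(s))$. If $\Pr(N_y(s)<e^B)\le1/n$, then $\norm{\nabla_cF-P(\Phi,c)}_2\lesssim n^{-1/2}$.
\end{lemma}

\begin{proof}
Let $z_c=\rho(Y_c^y)$. As in \eqref{eq:z}, $z_c^{-1}\le\prod_{x\in c}w_{u_x}$ and $z_c\ge1/(4n)$. By Lemma~\ref{lem:reset}, $P(\Phi,c)=\ln z_c$ except with probability $kn^{-13}$. Suppose that $N_y(s)\ge e^B$, and let $z^*$ be the factor by which $c$ multiplies $N_y(s)$. By \eqref{eq:cap} and \eqref{eq:expand},
\[
|z^*-z_c|\le\eta+\nu(\calE_1)+\sum_{x\in c}\nu(\xi_{u_x}=\infty)+\sum_{T\ne\emptyset}\norm{M_T}.
\]
Note that $\nu(\xi_{u_x}=\infty)\le\norm{M_{\{x\}}}$. By Lemma~\ref{lem:cap} and the argument for \eqref{eq:collision}, the $L^2$ norm of $z^*/z_c-1$ on this event is $\lesssim n^{-1/2}$.

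If $|z^*/z_c-1|\le1/2$, then $|\nabla_cF-\ln z_c|\le2|z^*/z_c-1|+n^{-\omega(1)}$. All other cases have total probability $\lesssim1/n$. By Lemma~\ref{lem:jump}, the error in those cases is at most $2L$ except with probability $C_kn^{-10}$, and it is always at most $2n$.
\end{proof}

\section{Properties of the random formula}\label{sec:random}

We now prove Lemmas~\ref{lem:clustered} and~\ref{lem:jump}, followed by a lemma that lets us return to a fixed number of clauses.

\subsection{Separation and freezing}

\begin{proof}[Proof of Lemma~\ref{lem:clustered}]
Let $\mathcal H$ be the binary entropy function in nats. The expected number of pairs of solutions at distance $xn'$ is at most $e^{n'\varphi(x)}$, where
\[
\varphi(x)=\mathcal H(x)-\bigl(1-(1-x)^k\bigr)\ln2+O(2^{-k}).
\]
For $\theta/2\le x\le1/k$, the first term is at most $(0.24k+2)x$ and the subtracted term is at least $0.34kx$. For $1/k\le x\le1/20$, they are at most $0.2$ and at least $0.43$, respectively. For $x\ge1/20$ we have $\varphi(x)\le-2(x-\frac12)^2+(1-x)^k+O(2^{-k})$. Here $(1-x)^k$ is at most $0.95^k$, and it is $O(2^{-k})$ when $x\ge\frac12-\frac1k$. So $\varphi$ is bounded above by a negative constant whenever $x\ge\theta/2$ and $|x-\frac12|\ge\theta/2$. This gives a partition with properties (i) and (ii).

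Given a solution $\sigma$, call a set $U$ of variables \emph{closed} if every clause whose only true literal is on a variable of $U$ contains a second variable of $U$. The set on which $\sigma$ differs from another solution is closed, and so is any union of closed sets. If (i) holds and (iii) fails, we can therefore find a solution with a closed set of size $xn'$, where $\theta/2<x\le\theta$. A random clause has exactly one variable in such a set with probability at least $0.9kx$. So the expected number of pairs $(\sigma,U)$ is at most
\[
\exp\bigl(n'\bigl[O(2^{-k})+x\ln(e/x)-0.6kx\bigr]\bigr)=e^{-\Omega(n)}.\qedhere
\]
\end{proof}

\subsection{Bounding the effect of a clause}

\begin{proof}[Proof of Lemma~\ref{lem:jump}]
Write $D=e^L+N_y(s)$. By Lemma~\ref{lem:clustered} we may assume that the Poisson formulas below are clustered. Call a literal $x$ \emph{$J$-costly} in a formula $\Psi$ if $D(\Psi\wedge x)\le e^{-J}D(\Psi)$, and let $b_J(\Psi)$ be the fraction of such literals.

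First, $b_2(\Psi)\le C\theta$ for every clustered $\Psi$. Indeed, suppose that a literal on $u$ is $2$-costly. Then $N_y(s)\ge(e^2-1)e^L$, and the clusters in which the literal is frozen to true have $\nu$-mass at most $1/6$. So $\nu(u\text{ is non-frozen})\ge1/3$ or $|\nu(\chi_u)|\ge1/3$. The claim follows because $\avg_u\nu(u\text{ is non-frozen})\le\theta$ and, by \eqref{eq:overlap}, $\avg_u\nu(\chi_u)^2\le3\theta+e^{-L}$.

Now let $\Psi$ consist of $\Phi$ and $O(\ln^3n)$ \emph{extra} clauses, which are independent and uniform with prescribed lengths. For $1\le l\le k-1$ put $g_l(J)=J^{-k/10}+n^{-(l-1)/2}$. Let $K_t$ be the least number such that $\Ex b_J(\Psi)\le K_tg_l(J)$ for all $J>0$ and all $l$, whenever at most $t$ variables have been deleted and there are at most $t\ln n$ extra clauses, each of length at least $l$. Trivially $K_t\le n^k$. We claim that
\begin{equation}\label{eq:K}
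K_t\le\tfrac12K_{t+1}+C_k\qquad(t\le\ln^2n).
\end{equation}

We may assume that $l\ge2$ and $J\ge4$. Let $x$ be a literal on $v$, and let $d$ be the number of clauses containing $\neg x$. Then $\Psi\wedge x$ is equivalent to $\Psi-v$ together with $d$ shortened clauses, which are again independent and uniform given their lengths. We have $D(\Psi)\le4D(\Psi-v)$. Add the shortened clauses one at a time. If $x$ is $J$-costly, one of them reduces $\ln D$ by at least $J/(2d)$. Every literal of that clause is then $J/(2d)$-costly in the formula to which it is added.

Suppose first that $v$ is in no extra clause, so that the shortened clauses have length $k-1$. The event $d>J/4$ has probability at most $C_kJ^{-k/10}$, and $d>\ln n$ has negligible probability. Since $b_2\le C\theta$, the other values of $d$ contribute at most
\[
2(C\theta)^{k-2}\,\Ex\bigl[d(2d)^{k/10}\bigr]K_{t+1}g_l(J)\le\tfrac14K_{t+1}g_l(J).
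\]
Here we used $\theta^k=2^{-k^2/3}$, while the expectation is $2^{k^2/10+O(k\ln k)}$.

The variable $v$ is in an extra clause with probability $O_k(\ln^3n/n)$. In that case all lengths are still at least $l-1$, and $d=O(\ln^3n)$ except with negligible probability. Using just one literal of each shortened clause, we bound the contribution by
\[
n^{-1}(\ln n)^{O(k)}K_{t+1}g_{l-1}(J)=o(1)K_{t+1}g_l(J).
\]
This proves \eqref{eq:K}, so $K_1\le C_k$. No literal is $J$-costly for $J>n$, and $g_{k-1}(J)\le2J^{-k/10}$ for $J\le n$. Hence $\Ex b_J\le C_kJ^{-k/10}$ when there are at most $\ln n$ extra clauses, all of length $k-1$.

If a clause reduces $F$ by $J$, its first literal is $J$-costly. This gives the first bound of the lemma. For the second, use $D(\Phi)\ge D(\Phi\wedge v)$ and add the shortened clauses to $\Phi-v$ one at a time. The resulting bound is $C_k\Ex[d(J/d)^{-k/10}]$, up to a negligible term.
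\end{proof}

\subsection{Isolated clauses}

A clause is \emph{isolated} if it shares no variable with another clause. Deleting it divides $Z$ by exactly $1-2^{-k}$.

\begin{lemma}\label{lem:isolated}
Let $m'=\alpha n+O(\sqrt n)$. Deleting a uniformly chosen isolated clause from $\Phi(k,n,m')$ gives a formula within total variation distance $O_k(n^{-1/2})$ of $\Phi(k,n,m'-1)$.
\end{lemma}

\begin{proof}
Suppose that a formula with $m'-1$ clauses has $U$ unused variables and $I$ isolated clauses. The ratio of its probabilities under the two distributions is $m'\binom Uk/\bigl(\binom nk(I+1)\bigr)$. By the bounded differences inequality, $U$ and $I$ are within $O_k(\sqrt n)$ in $L^2$ of $ne^{-k\alpha}$ and $m'e^{-k^2\alpha}$. So the amount by which the ratio falls short of $1$ has mean $O_k(n^{-1/2})$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\begin{lemma}\label{lem:compute}
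Given $\Phi$, $c$ and sufficiently many, but $O(\log n)$, bits of $y$, one can compute $P(\Phi,c)$ to within $n^{-2}$ in polynomial time, except with probability $n^{-4}$ over $\Phi$.
\end{lemma}

\begin{proof}
Unfold the plain recursion into a tree of depth $R$. Its expected size is $\lesssim n^5$, and we return $0$ if it has more than $n^{10}$ nodes. Give the leaves independent uniform signs, and give each node a fair coin that is used if its size exceeds $L$. These choices determine all the marks. The quantity $\rho^{\mathrm{pl}}(Y_c^y)$ is the mean of $Y_c^y$ after reweighting the choices by the product of $X^y$ over the nodes.

Only sizes and marginals are needed for this. Keep both $p(+1)$ and $p(-1)$, and evaluate each $Y_c$ without subtraction, as $p_1+(1-p_1)p_2+\cdots$. All intermediate values are $0$ or lie between $2^{-\mathrm{poly}(n)}$ and $2$. Round the non-zero ones to powers of $1+n^{-C}$. Sizes and zeros are unaffected, and relative errors add up along the tree. For large $C$, every weight therefore changes by a factor $1+O(n^{-3})$. The same is true when $y$ is rounded to $C\log_2n$ bits. There are polynomially many rounded values, so their weighted distributions can be computed from the leaves upwards, one slot at a time.
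\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first work with the Poisson formula on $n$ variables. Call an event \emph{likely} if it has probability $1-O_k(n^{-1/k})$.

\emph{Choice of $y$ and $s_0$.} A random clause is frozen to false on a given cluster with probability at least $2^{-k-1}$. The formula is still satisfiable w.h.p.\ after its density is raised by $2^{-k/200}/2$. So w.h.p.\ it has at least $\exp(2^{-k/200}2^{-k-3}n)$ clusters. Since $s_-(y_0)\le C2^{-k}n$, each cluster contributes at least $\exp(-Cy_02^{-k}n)$ to $N_{y_0}(s_-(y_0))$. Thus the continuous function
\[
G(y,s)=\Ex\ln(e^L+N_y(s))
\]
satisfies $G(y_0,s_-(y_0))=\Omega(n)$. Also $G(1,2n)\le L+1$. Move along the curve $(y,s_-(y))$ from $y=y_0$ to $y=1$, and then increase $s$. We find $y$ and $s_0$ such that
\[
G(y,s_0)=\Lambda\sqrt n,\qquad s_0\ge s_-(y),\qquad\text{and }s_0=s_-(y)\text{ unless }y=1.
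\]
Put $F=\ln(e^L+N_y(s_0))$. By Lemma~\ref{lem:jump}, $\norm{\nabla_cF}_{k/20}\le C_k$. Since $\Lambda\ge L$, \eqref{eq:poincare} shows that
\begin{equation}\label{eq:Frange}
\tfrac12\Lambda\sqrt n\le F\le2\Lambda\sqrt n\qquad\text{with probability }1-O_k(n^{-5}).
\end{equation}

\emph{The quantity $F$ determines $\ln Z$.} Let $s^*$ be the largest $s$ with $N_y(s)\ge e^B$, and put $s_1=s_0+3\Lambda\sqrt n/y$. By Lemma~\ref{lem:cap} and Markov's inequality, it is likely that the integral of $\eta$ over $[s_0,\min\{s^*,s_1\}]$ is $\lesssim1$. Integrating \eqref{eq:slope} and using \eqref{eq:Frange}, we see that it is likely that
\begin{equation}\label{eq:front}
s_0<s^*<s_1\qquad\text{and}\qquad|s^*-s_0-F/y|\lesssim1.
\end{equation}
If $y=1$, then $Z\ge e^{s^*}N_1(s^*)\ge e^{s^*}$. If $y<1$, then $s_1\le n\bar e(y)-\Lambda\sqrt n$, and Lemma~\ref{lem:large} applies to $\lfloor s^*\rfloor$. In both cases it is likely that $\ln Z\ge s^*-1$.

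For the upper bound, write $\Phi$ as the union of a Poisson formula $\Phi_0$ and an independent Poisson batch of clauses with mean $2^{k+2}B$. The laws of $\Phi_0$ and $\Phi$ are within total variation distance $\delta$, so \eqref{eq:front} is likely for $\Phi_0$ too. Lemma~\ref{lem:jump} gives $\Ex|F(\Phi_0)-F(\Phi)|\lesssim1$. It is therefore likely that $s^*(\Phi_0)-s^*(\Phi)\lesssim1$.

At most $e^B$ clusters of $\Phi_0$ have $S_\gamma\ge s^*(\Phi_0)$, and each survives the batch with probability at most $e^{-2B}$. Since $y\le1$, the other clusters contain at most $e^{s^*(\Phi_0)+B}$ solutions in total. We conclude that it is likely that
\begin{equation}\label{eq:ZF}
|\ln Z(\Phi)-s_0-F/y|\lesssim1.
\end{equation}

\emph{Estimating $F$.} The algorithm gives the clauses of $\Phi$ independent uniform times $t_c\in[0,1]$. Let
\[
\widehat H(c,t)=\Ex[P(\Phi,c)\mid\text{clauses before }t],\qquad \calL=\sum_{c\in\Phi}\widehat H(c,t_c)-m\int_0^1\Ex_c\widehat H(c,t)\,dt.
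\]
By \eqref{eq:CO}, Jensen's inequality, \eqref{eq:Frange} and Lemma~\ref{lem:gradient},
\[
\Ex\bigl[(F-\Lambda\sqrt n-\calL)^2\bigr]\le m\,\norm{\nabla_cF-P(\Phi,c)}_2^2\lesssim1.
\]
This remains true when $P$ is replaced by the value computed in Lemma~\ref{lem:compute}. The algorithm estimates each $\widehat H(c,t_c)$ by drawing the later clauses afresh $n^3$ times. It estimates the integral in the same way, with $c$ and $t$ also drawn at random. Since $|P|\le\ln(4n)$, it is likely that the total sampling error is at most $1$. By \eqref{eq:ZF}, it is likely that the estimate
\[
s_0+(\Lambda\sqrt n+\calL)/y
\]
differs from $\ln Z(\Phi)$ by $\lesssim1$.

\emph{A fixed number of clauses.} Conditioned on having $m'$ clauses, the Poisson formula is distributed as $\Phi(k,n,m')$. Each $m'\in[m-n^{1/2-1/(2k)},m]$ has probability $\Omega_k(n^{-1/2})$. So for one such $m'$, the estimate fails with conditional probability $O_k(n^{-1/(2k)})$.

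Given $\Phi(k,n,m)$, the algorithm deletes $m-m'$ random isolated clauses, computes the estimate for the remaining formula, and adds $(m-m')\ln(1-2^{-k})$. This defines $\ln\widehat Z$. By Lemma~\ref{lem:isolated}, the remaining formula is within total variation distance $o(1)$ of $\Phi(k,n,m')$, so the algorithm succeeds w.h.p. The advice consists of $m'$ and the first $O(\log n)$ bits of $y$ and of $s_0+\Lambda\sqrt n/y$.
\end{proof}

\appendix
\section{Notation reference}

\begin{center}
\begin{tabular}{lll}
Symbol & Meaning & Section\\ \hline
$\lesssim$, $\delta$, $\nabla_c$ & Asymptotic notation; effect of adding a clause & \ref{sec:notation}\\
$S_\gamma$, $N_y(s)$ & Log-size of a cluster; capped sum over clusters & 1, \ref{sec:clusters}\\
$\xi_u$, $\chi_u$, $e_u$ & Mark, frozen value and local entropy of a variable & \ref{sec:clusters}\\
$X$, $I_\pm$, $O_\pm$, $\Act$ & Functions of the marks in a star & \ref{sec:star}\\
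$\rho$, $\hat\rho$, $w$, $\Delta$ & Message, raw update, weight and distance & \ref{sec:star}\\
$W$, $\Omega$, $E_0$, $E_1$ & Normalisation, weight and envelopes of a star & \ref{sec:star}\\
$\bar e(y)$, $\zeta$ & Predicted local entropy and its fluctuation & \ref{sec:messages}\\
$\nu$, $\eta$ & Distribution on clusters; mass affected by the cap & \ref{sec:analysis}\\
$\eps_t$, $x_t$ & Norms of the joint moments and of $\eta$ & \ref{sec:analysis}
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{AC08} D.~Achlioptas and A.~Coja-Oghlan. Algorithmic barriers from phase transitions. In \emph{FOCS}, pages 793--802, 2008.

\bibitem{AR09} D.~Achlioptas and F.~Ricci-Tersenghi. Random formulas have frozen variables. \emph{SIAM J. Comput.}, 39(1):260--280, 2009.

\bibitem{App09} D.~Applebaum. \emph{L\'evy Processes and Stochastic Calculus}. Cambridge University Press, second edition, 2009.

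\bibitem{BH21} G.~Bresler and B.~Huang. The algorithmic phase transition of random $k$-SAT for low degree polynomials. In \emph{FOCS}, 2021.

\bibitem{CGG} Z.~Chen, A.~Galanis, L.~A. Goldberg, H.~Guo, A.~Herrera-Poyatos, N.~Mani and A.~Moitra. Fast sampling of satisfying assignments from random $k$-SAT with applications to connectivity. arXiv:2206.15308.

\bibitem{CLW} Z.~Chen, A.~Lonkar, C.~Wang, K.~Yang and Y.~Yin. Counting random $k$-SAT near the satisfiability threshold. In \emph{STOC}, 2025. arXiv:2411.02980.

\bibitem{Coj10} A.~Coja-Oghlan. A better algorithm for random $k$-SAT. \emph{SIAM J. Comput.}, 39(7):2823--2864, 2010.

\bibitem{DSS} J.~Ding, A.~Sly and N.~Sun. Proof of the satisfiability conjecture for large $k$. \emph{Ann. of Math.}, 196(1):1--388, 2022.

\bibitem{GGGY} A.~Galanis, L.~A. Goldberg, H.~Guo and K.~Yang. Counting solutions to random CNF formulas. \emph{SIAM J. Comput.}, 50(6):1701--1738, 2021. arXiv:1911.07020.

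\bibitem{GSZ} A.~Galanis, D.~\v{S}tefankovi\v{c} and X.~Zhang. Sampling solutions of random $k$-SAT up to the reconstruction threshold. arXiv:2612.35227.

\bibitem{HLY} K.~He, Z.~Li and K.~Yang. Condensation and counting in random $k$-SAT. arXiv:2612.43793.

\bibitem{HWY} K.~He, K.~Wu and K.~Yang. Improved bounds for sampling solutions of random CNF formulas. In \emph{SODA}, 2023. arXiv:2207.11892.

\bibitem{KMRSZ} F.~Krzakala, A.~Montanari, F.~Ricci-Tersenghi, G.~Semerjian and L.~Zdeborov\'a. Gibbs states and the set of solutions of random constraint satisfaction problems. \emph{Proc. Natl. Acad. Sci. USA}, 104(25):10318--10323, 2007.

\bibitem{LP11} G.~Last and M.~D. Penrose. Martingale representation for Poisson processes with applications to minimal variance hedging. \emph{Stochastic Process. Appl.}, 121(7):1588--1606, 2011.

\bibitem{MMZ05} M.~M\'ezard, T.~Mora and R.~Zecchina. Clustering of solutions in the random satisfiability problem. \emph{Phys. Rev. Lett.}, 94:197205, 2005.

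\bibitem{MPZ02} M.~M\'ezard, G.~Parisi and R.~Zecchina. Analytic and algorithmic solution of random satisfiability problems. \emph{Science}, 297(5582):812--815, 2002.

\bibitem{Moi19} A.~Moitra. Approximate counting, the Lov\'asz local lemma, and inference in graphical models. \emph{J. ACM}, 66(2):Art.~10, 2019.

\bibitem{MRS08} A.~Montanari, F.~Ricci-Tersenghi and G.~Semerjian. Clusters of solutions and replica symmetry breaking in random $k$-satisfiability. \emph{J. Stat. Mech.}, P04004, 2008.

\bibitem{MS07} A.~Montanari and D.~Shah. Counting good truth assignments of random $k$-SAT formulae. In \emph{SODA}, pages 1255--1264, 2007.

\bibitem{NSS} D.~Nam, A.~Sly and Y.~Sohn. One-step replica symmetry breaking of random regular NAE-SAT, I and II. arXiv:2011.14270 and arXiv:2112.00152.

\bibitem{SSZ} A.~Sly, N.~Sun and Y.~Zhang. The number of solutions for random regular NAE-SAT. In \emph{FOCS}, pages 724--731, 2016.

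\bibitem{Tal01} M.~Talagrand. The high temperature case for the random $K$-sat problem. \emph{Probab. Theory Related Fields}, 119:187--212, 2001.

\bibitem{WYYZ} C.~Wang, Y.~Yin, Y.~Yu and Y.~Zhang. Single-site Glauber dynamics samples solutions of random $k$-SAT up to reconstruction. arXiv:2612.37672.

\bibitem{Wei06} D.~Weitz. Counting independent sets up to the tree threshold. In \emph{STOC}, pages 140--149, 2006.

\end{thebibliography}
\end{document}
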